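\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\E{\mathbb E}
\renewcommand\P{\mathbb P}
\newcommand\e{\mathrm e}
\newcommand\di{\mathrm d}
\newcommand\cT{\mathcal T}
\newcommand\cG{\mathcal G}
\newcommand\cB{\mathcal B}
\newcommand\cV{\mathcal V}
\newcommand\fM{\mathfrak M}
\newcommand\fm{\mathfrak m}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
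\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\pa}[1]{\left( #1 \right)}

\begin{document}

\title[Wegner estimates at two energies]{Local Wegner estimates at two energies and smoothness of the ac-conductivity at arbitrary disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 82B44; Secondary 47B80, 60H25, 81Q10}

\begin{abstract}
For lattice Anderson Hamiltonians whose potential and hopping are both random, with suitably smooth distributions, we prove that the ac-conductivity exists and is infinitely differentiable at all nonzero frequencies and all Fermi energies. The dimension and the strength of the disorder are arbitrary, and localization is not assumed. Gaussian band matrices of fixed width on $\Z^d$ are included. We show that the averaged product of a retarded and an advanced Green's function at distinct energies is smooth up to the real axis and decays faster than any power of the distance. When only the potential is random, with a bounded density, we prove the optimal local Wegner estimate at two distinct energies.
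\end{abstract}

\maketitle

\section{Introduction}

This paper is about Wegner estimates that involve two energies, and about the quantity they should control, the electrical conductivity. We prove that if the hopping is random as well as the potential, then the ac-conductivity is a smooth function at all nonzero frequencies, in any dimension and at any disorder. If only the potential is random, we prove a local Wegner estimate at two energies.

We work with real symmetric random operators on $\ell^2(\Z^d)$ with matrix elements
\begin{equation}\label{model}
H_\omega(x,y)=\begin{cases}\omega_{\{x,y\}}&\text{if } x-y\in\mathcal R,\\ 0&\text{otherwise},\end{cases}
\end{equation}
where $\mathcal R=-\mathcal R$ is a finite subset of $\Z^d$ containing $0$. The unordered pairs $e=\{x,y\}$ with $x-y\in\mathcal R$, including those with $x=y$, are called bonds. The random variables $\omega_e$ are independent. The diagonal entries form the potential and the others form the hopping. We write $P_\omega(I;x,y)$ and $G_\omega(z;x,y)$ for the kernels of $\chi_I(H_\omega)$ and $(H_\omega-z)^{-1}$.

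If the potential has a bounded density, averaging over one variable gives
\begin{equation}\label{W1}
\E\set{P_\omega(I;x,x)}\le C\abs{I}.
\end{equation}
This is the local form of Wegner's estimate \cite{W}. Combes, Germinet and Klein \cite{CGK} proved local Wegner estimates in the continuum and used them to bound the density of states. Transport involves pairs of energies, so we ask for a \emph{local Wegner estimate at two energies}:
\begin{equation}\label{W2}
\E\set{P_\omega(I_1;x,x)P_\omega(I_2;y,y)}\le C_\delta\abs{I_1}\abs{I_2}\quad\text{if }\dist(I_1,I_2)\ge\delta .
\end{equation}
Minami's estimate \cite{M} and its extension in \cite{CGK1} give the product $\abs{I_1}\abs{I_2}$ for nested intervals. Disjoint intervals are different, and Aizenman and Warzel \cite{AW} showed that the product bound fails for a system of two sites. Klopp \cite{Kl2} obtained weaker decorrelation estimates in the region of localization, for $d=1$ or for energies more than $2d$ apart.

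The conductivity requires more than \eqref{W2}. Kubo's formula sums two-energy correlations over the whole lattice, so these correlations must also decay in space. In the absence of such decay, Klein, Lenoble and M\"uller \cite{KLM} defined the ac-conductivity as a measure in the frequency, and left open whether it has a density; see also \cite{KM,CGH}. Bellissard and Hislop \cite{BH} proved analyticity of the correlations at separated energies, for analytic distributions at strong disorder. For band matrices the conductivity was computed in the limit of infinite band width by Khorunzhy and Pastur \cite{KP}. We know of no regularity result for $d\ge2$ at a fixed disorder that is not large. Even for one energy, smoothness results such as \cite{DKM} rely on localization. Products of retarded and advanced Green's functions are harder still, because the two factors are holomorphic in opposite half-planes of the potential; see \cite{DFS} for a recent discussion.

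In Theorem~\ref{thmmain} we prove smoothness and rapid decay of such products for operators with random hopping, which may be arbitrarily weak. Smoothness of the conductivity is Corollary~\ref{corcond}. In Theorem~\ref{thmW2} we prove \eqref{W2} for the usual Anderson model, at all energies and all disorders.

We do not prove the spatial decay when the hopping is deterministic. For that model we obtain a density for the conductivity only in the region of localization. We make no claim about zero frequency or about operators in the continuum.

\section{Results}

We use the maximum norm $\abs{x}$ on $\Z^d$ and the boxes
\[
\Lambda_L(x)=\set{y\in\Z^d;\ \abs{y-x}\le L}.
\]
The symbol $\chi_J$ stands for the indicator of a set $J$ and for the associated projection, and $\chi_x=\chi_{\{x\}}$. We fix an integer $\varrho\ge1$ with $\mathcal R\subset\Lambda_\varrho(0)$. The letters $c,C$ denote positive constants that may change from line to line.

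\begin{definition}\label{deftame}
A probability density $\rho$ on $\R$ is tame if it is bounded and $C^\infty$, and for every $k\ge0$ there is $C_k$ such that
\begin{equation}\label{tame}
\abs{t}+\frac{\abs{\rho^{(k)}(t)}}{\rho(t)}\le C_k\pa{1+\abs{\log\rho(t)}}^{C_k}\quad\text{whenever }\rho(t)>0 .
\end{equation}
An Anderson Hamiltonian with random hopping is an operator \eqref{model} in which each $\omega_e$ has a tame density $\rho_e$, and $\rho_e$ is unchanged when $e$ is translated.
\end{definition}

Gaussian densities are tame. So are the affine images of the bump $C\e^{-1/(1-t^2)}\chi_{]-1,1[}(t)$, and, by Jensen's inequality, their convolutions with any compactly supported probability measure. Thus the definition covers real Gaussian band matrices on $\Z^d$. It also covers the Anderson model with any bounded i.i.d.\ potential, once an arbitrarily small independent noise with a bump density is added to each diagonal and nearest-neighbor entry.

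A tame density satisfies $\rho(t)\le C\e^{-c\abs{t}^c}$ and is a Schwartz function. In particular $\int\rho^{1/2}<\infty$, so
\begin{equation}\label{tail}
\P\set{\theta_e\ge\tau}\le C\e^{-\tau/2},\quad\text{where }\theta_e:=1+\abs{\log\rho_e(\omega_e)} .
\end{equation}
With probability one the entries of $H_\omega$ grow more slowly than any power of the distance to the origin. Hence $H_\omega$ is essentially self-adjoint on finitely supported vectors.

\begin{theorem}\label{thmmain}
Let $H_\omega$ be an Anderson Hamiltonian with random hopping, in any dimension. Let $\delta\in]0,1[$ and let $k_1,k_2,p\ge0$ be integers. There is a constant $C$ such that
\begin{equation}\label{main}
\abs{\partial_{z_1}^{k_1}\partial_{z_2}^{k_2}\,\E\set{\fm(\omega)\,G_\omega(z_1;x_1,y_1)\,G_\omega(z_2;x_2,y_2)}}\le \frac{C}{\pa{1+\abs{x_1-y_1}+\abs{x_2-y_2}}^{p}}
\end{equation}
for all $x_1,y_1,x_2,y_2\in\Z^d$, every product $\fm(\omega)$ of zero, one or two off-diagonal entries of $H_\omega$, and all
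\[
z_1,z_2\in\C\setminus\R\quad\text{with}\quad\abs{z_1},\abs{z_2}\le\delta^{-1}\quad\text{and}\quad\abs{\Rea z_1-\Rea z_2}\ge\delta .
\]
\end{theorem}

The imaginary parts of $z_1$ and $z_2$ may have opposite signs and may be arbitrarily small. The separation of the real parts cannot be dropped, since $\sum_y\abs{G_\omega(z;0,y)}^2=\Ima G_\omega(z;0,0)/\Ima z$.

We recall Kubo's formula; see \cite{BGKS,KLM,KM,CGH}. The velocity in the first coordinate direction has the kernel $\cV_\omega(x,y)=i\,(y-x)_1H_\omega(x,y)$. The velocity correlation measure is the finite positive measure $\fM$ on $\R^2$ such that, for bounded Borel functions $f_1,f_2$,
\begin{equation}\label{defM}
\int f_1\otimes f_2\,\di\fM=\sum_{x,y,y'}\E\set{f_1(H_\omega)(0,y)\,\cV_\omega(y,y')\,f_2(H_\omega)(y',x)\,\cV_\omega(x,0)} .
\end{equation}
The sum converges absolutely, by the Cauchy--Schwarz inequality and translation invariance. At zero temperature and Fermi energy $E_F$, the conductivity measure is given on Borel sets $B\subset]0,\infty[$ of frequencies by
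\begin{equation}\label{Kubo}
\Sigma_{E_F}(B)=\pi\int_{E_1\le E_F<E_2}\frac{\chi_B(E_2-E_1)}{E_2-E_1}\,\di\fM(E_1,E_2).
\end{equation}
It is extended evenly to negative frequencies. Its density, if there is one, is the ac-conductivity.

\begin{corollary}\label{corcond}
Let $H_\omega$ be an Anderson Hamiltonian with random hopping. Then $\fM$ has a $C^\infty$ density $m$ on $\set{E_1\ne E_2}$. For every $E_F\in\R$ the measure $\Sigma_{E_F}$ is absolutely continuous on $]0,\infty[$, and its density
\[
\sigma(E_F,\nu)=\frac\pi\nu\int_{E_F-\nu}^{E_F}m(E,E+\nu)\,\di E
\]
is a $C^\infty$ function on $\R\times]0,\infty[$.
\end{corollary}

\begin{proof}
Take $f_j(E)=(E-z_j)^{-1}$ in \eqref{defM}. For each $y$ there are boundedly many nonzero terms, and they obey \eqref{main} with $\abs{x_1-y_1}=\abs y$. The Poisson integral of $\fM$ in both variables at height $\eta$ is a linear combination of the four sums with $z_j=E_j\pm i\eta$. So all its derivatives are bounded on compact subsets of $\set{E_1\ne E_2}$, uniformly as $\eta\downarrow0$. This gives $m$, and \eqref{Kubo} gives $\sigma$.
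\end{proof}

In particular, a mobility edge produces no singularity in the conductivity at any nonzero frequency.

We now turn to the usual Anderson model,
\begin{equation}\label{And}
(H_\omega\psi)(x)=-\sum_{x'\sim x}\psi(x')+\omega_x\psi(x),
\end{equation}
where $x'\sim x$ are nearest neighbors and the $\omega_x$ are i.i.d.\ with a bounded density supported in $[-M,M]$. Its restriction to a box $\Lambda$ with periodic boundary condition is denoted by $H_\omega^{(\Lambda)}$.

\begin{theorem}\label{thmW2}
The Anderson model \eqref{And} satisfies \eqref{W2} for all $\delta>0$, all intervals $I_1,I_2$ and all $x,y$. So does $H_\omega^{(\Lambda)}$, uniformly in boxes $\Lambda$ larger than a size depending only on $d$. In particular,
\[
\E\set{\tr\chi_{I_1}(H_\omega^{(\Lambda)})\,\tr\chi_{I_2}(H_\omega^{(\Lambda)})}\le C_\delta\abs{I_1}\abs{I_2}\abs{\Lambda}^2\quad\text{if }\dist(I_1,I_2)\ge\delta .
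\]
\end{theorem}

\begin{corollary}\label{corAnd}
Let $H_\omega$ be the Anderson model \eqref{And}.
\begin{enumerate}[\upshape(i)]
\item For all $x,y$, and with no averaging in time,
\[
\lim_{t\to\infty}\E\set{\abs{\e^{-itH_\omega}(x,y)}^2}=\E\set{\textstyle\sum_{E}\abs{P_\omega(\{E\};x,y)}^2}.
\]
\item Let $I=[E_F-\nu_0,E_F]$ be an interval of dynamical localization, in the sense that $\sum_y\E\sup_{\abs f\le\chi_I}\abs{f(H_\omega)(0,y)}<\infty$. Then $\Sigma_{E_F}$ is absolutely continuous on $]0,\nu_0]$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $2\abs{P_\omega(B;x,y)}\le P_\omega(B;x,x)+P_\omega(B;y,y)$. By Theorem~\ref{thmW2}, each measure $\E\set{P_\omega(\cdot\,;x,y)\otimes P_\omega(\cdot\,;x',y')}$ is therefore absolutely continuous off the diagonal. Part (i) follows from the Riemann--Lebesgue lemma, the limit being the mass of the diagonal. In part (ii), \eqref{defM} writes the restriction of $\fM$ to $I\times\R$ as a series of such measures that converges in total variation.
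\end{proof}

\section{Proof of smoothness at two energies}

The proof has three parts. First, we dilate $H_\omega-E_*$ near a site, where $E_*$ lies between the two energies. This moves the two energies in opposite directions, so an imaginary dilation acts as an absorber for both Green's functions. Second, we show that for nonnegative pluriharmonic functions of the boundary data of a box, an absorber deep inside the box cannot increase the average by much. This replaces the exact absorption produced by a Cauchy potential \cite{L}. Third, we turn this bound into an inequality of Bohr's type \cite{Bo}, with a constant so close to $1$ that it can be applied in many boxes at once. Dilations of the random variables were used for Wegner estimates at one energy in \cite{Kl1,KN}.

In this section constants may depend on the model, on $\delta$, and on the orders of the derivatives involved.

\subsection{Two simple lemmas}

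\begin{lemma}\label{lemT}
Let $\psi\in C^{N+1}([0,1])$ satisfy $\abs{\psi^{(a)}(s)}\le As^{-N}$ for $0<s\le1$ and $0\le a\le N+1$. Then $\abs{\psi(0)}\le4A$.
\end{lemma}

\begin{proof}
Taylor's formula at $s=1$ gives
\[
\abs{\psi(0)}\le\sum_{a=0}^N\frac{\abs{\psi^{(a)}(1)}}{a!}+\int_0^1\frac{s^N}{N!}\abs{\psi^{(N+1)}(s)}\di s\le(\e+1)A.\qedhere
\]
\end{proof}

The second lemma is the Combes--Thomas estimate.

\begin{lemma}\label{lemCT}
Let $\Gamma\subset\Z^d$. Let $D$ act on $\ell^2(\Gamma)\otimes\C^2$ as the sum of a self-adjoint operator of range $\varrho$ and a bounded diagonal operator with imaginary part at least $s\in]0,1]$. If the off-diagonal entries in the rows indexed by $\Lambda_R(x)$ are bounded by $M\ge1$, then
\[
\norm{(1-\chi_{\Lambda_R(x)})D^{-1}\chi_x}\le2s^{-1}\e^{-csR/M}.
\]
\end{lemma}

\begin{proof}
Let $f(y)=csM^{-1}\min\set{\abs{y-x},R}$. For small $c$ we have $\norm{\e^fD\e^{-f}-D}\le s/2$. Since $\norm{D^{-1}}\le s^{-1}$, it follows that $\norm{\e^fD^{-1}\e^{-f}}\le2s^{-1}$.
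\end{proof}

\subsection{Local dilations}

Given $z_1,z_2$ as in Theorem~\ref{thmmain}, let $\sigma_j=-\sgn\Ima z_j$. If $\sigma_1=\sigma_2$ we set $E_*=2\sigma_1/\delta$. Otherwise we set $E_*=\frac12\Rea(z_1+z_2)$. In the second case we may assume $\sigma_1\Rea(z_2-z_1)>0$, since conjugating both $z_j$ conjugates the expectation in \eqref{main}. In both cases $w_j:=\sigma_j(E_*-z_j)$ satisfies
\begin{equation}\label{wj}
\Rea w_j\ge\delta/2,\qquad\Ima w_j>0,\qquad\abs{w_j}\le3/\delta .
\end{equation}
From now on $\sigma_1,\sigma_2$ and $E_*$ are fixed, and $w_1,w_2$ are the variables. All bounds are uniform in $\abs{E_*}\le2/\delta$. On $\ell^2(\Z^d)\otimes\C^2$ we define
\[
K_\omega=\sigma_1(H_\omega-E_*)\oplus\sigma_2(H_\omega-E_*).
\]
Up to signs, the two Green's functions are matrix elements of $(K_\omega+w_1\oplus w_2)^{-1}$. We keep the notation $\chi_J$ for $\chi_J\otimes1$, and say that an operator $Y$ is supported in $J$ if $Y=\chi_JY\chi_J$.

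Let $\eta>0$ be small. We call a nonrandom diagonal operator $W$ \emph{admissible} if its entries have real part at least $\delta/4$, imaginary part at least $\eta$, and modulus at most $6/\delta$. For such $W$ and a finitely supported $b\colon\Z^d\to\C$ we set
\[
Z(\omega,b)=K_\omega+W\e^{b/2}.
\]
The entries of $W$ have arguments in $[c\eta,\pi/2[$. Hence $\Ima Z(\omega,b)>0$ if $-c\eta<\Ima b<\pi$. Now suppose that, for some $s\in]0,1]$,
\begin{equation}\label{bcond}
\supp b\subset J,\qquad\abs{\Rea b}\le1,\qquad s\le\Ima b\le3\ \text{ on }J .
\end{equation}
Since $3<\pi$, we then have
\begin{equation}\label{ImZ}
\Ima Z(\omega,b)\ge c\,(\eta+s\chi_J).
\end{equation}

For a real finitely supported $a$, define the configuration $\Phi_a\omega$ by
\[
H_{\Phi_a\omega}-E_*=\e^{-a/4}(H_\omega-E_*)\e^{-a/4}.
\]
This changes the hopping, which is why the hopping has to be random. We have
\begin{equation}\label{cov}
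Z(\Phi_a\omega,b)=\e^{-a/4}Z(\omega,a+b)\e^{-a/4}.
\end{equation}
For a finite set $J$, let $\Phi^J_t=\Phi_{t\chi_J}$, let $\cB(J)$ be the set of bonds that meet $J$, and let $\Theta_J=\max_{e\in\cB(J)}\theta_e$. The flow $\Phi_t^J$ moves only the variables with $e\in\cB(J)$. It multiplies $\omega_e-c_e$ by $\e^{-\kappa_et}$, where $\kappa_e\in\{\frac14,\frac12\}$, $c_e=E_*$ on the diagonal, and $c_e=0$ off the diagonal.

We call $F(\omega,\zeta)$ \emph{$J$-covariant} if it is holomorphic in $\zeta$ near the strip $0\le\Ima\zeta\le1$, is bounded locally uniformly in $\zeta$ by a polynomial in finitely many $\omega_e$, and satisfies $F(\Phi^J_t\omega,\zeta)=F(\omega,\zeta+t)$ for $t\in\R$.

\begin{lemma}\label{lemS}
Let $F$ be $J$-covariant, with $\abs{F(\omega,is)}\le s^{-N}F_0(\omega)$ for $0<s\le1$. Let $g$ be a smooth function of $(\omega_e)_{e\in\cB(J)}$ with bounded derivatives, those of orders $0,\dots,N+1$ being bounded by $\gamma$. Then
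\[
\abs{\E\set{g\,F(\cdot,0)}}\le C_N\gamma\,\E\set{(\abs J\Theta_J)^{C_N}\chi_{\supp g}\,F_0}.
\]
\end{lemma}

\begin{proof}
Let $\rho_J=\prod_{e\in\cB(J)}\rho_e$ and $\Psi(\zeta)=\E\set{gF(\cdot,\zeta)}$. By covariance, $\Psi(\zeta+t)$ is obtained from $\Psi(\zeta)$ by replacing the Schwartz density $g\rho_J$ with its image under $\Phi^J_t$. Differentiating in $t$ gives
\[
\Psi^{(a)}(\zeta)=\E\set{\rho_J^{-1}\mathcal D^a(g\rho_J)\,F(\cdot,\zeta)},\qquad\mathcal Df=\sum_{e\in\cB(J)}\kappa_e\,\partial_{\omega_e}\pa{(\omega_e-c_e)f}.
\]
By \eqref{tame}, $\rho_J^{-1}\abs{\mathcal D^a(g\rho_J)}\le C\gamma(\abs J\Theta_J)^C\chi_{\supp g}$ for $a\le N+1$. Now apply Lemma~\ref{lemT} to $s\mapsto\Psi(is)$.
\end{proof}

\subsection{Functions of the boundary data}

We use the scales
\[
\lambda=\log(1/\eta),\qquad\tau=(\log\lambda)^2,\qquad\ell=\lfloor\lambda^{1/(d+1)}\rfloor,\qquad L=\lceil\lambda^3\rceil .
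\]
As usual, $O(\eta^\infty)$ means $O(\eta^p)$ for every $p$, and $O(\lambda^{-\infty})$ means $O(\lambda^{-p})$ for every $p$.

Fix concentric boxes $Q=\Lambda_L(x_0)$, $B^\circ=\Lambda_{3L-\varrho}(x_0)$ and $B=\Lambda_{3L}(x_0)$, and let $\partial B=B\setminus B^\circ$. Every bond that meets $B^\circ$ lies in $B$. Let $\cT$ be the set of all matrices $X$ on $\ell^2(B)\otimes\C^2$ for which $\Ima X=(X-X^*)/2i$ is positive definite.

\begin{definition}
A holomorphic function $h$ on $\cT$ is exterior if $h(X)$ depends only on $\chi_{\partial B}X^{-1}\chi_{\partial B}$.
\end{definition}

We write $\partial_Y^kh(X)$ for the $k$-th derivative of $u\mapsto h(X+uY)$ at $u=0$. For $b$ supported in $B^\circ$, the symbols $h(\omega,b)$ and $\partial_Y^kh(\omega,b)$ denote the values at $X=\chi_BZ(\omega,b)\chi_B$. If $h$ is exterior and $a$ is real and supported in $B^\circ$, then \eqref{cov} gives
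\begin{equation}\label{covh}
h(\Phi_a\omega,b)=h(\omega,a+b).
\end{equation}

In this subsection and the next, $h$ is an exterior function with
\[
\abs h\le2\qquad\text{and}\qquad v:=\Rea h\ge0 .
\]
All estimates are uniform in $h$, in $x_0$ and in the admissible operator $W$.

\begin{lemma}\label{lemH}
Let $J\subset B$, $s,s'\in]0,1]$, and $X,X'\in\cT$ with $\Ima X\ge s\chi_J$ and $\Ima X'\ge s'\chi_J$.
\begin{enumerate}[\upshape(i)]
\item If $Y$ is supported in $J$ and $k\ge1$, then $\abs{\partial_Y^kh(X)}\le2\,k!\,(\norm Y/s)^k\,v(X)$.
\item If $X-X'$ is supported in $J$ and $\norm{X-X'}\le M$ with $M\ge1$, then $v(X)\le27M^2(ss')^{-1}v(X')$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $X+uY\in\cT$ for $\abs u<s/\norm Y$. So (i) is Carath\'eodory's bound on the Taylor coefficients of a function with nonnegative real part.

For (ii), note that $u\mapsto v(X+u\chi_J)$ is nonnegative and harmonic for $\Ima u>-s$. By Harnack's inequality, $v(X)$ and $v(X+2iM\chi_J)$ agree within a factor $3M/s$. The same holds for $X'$ with the factor $3M/s'$. Finally, $X+2iM\chi_J+u(X'-X)\in\cT$ for $\abs u<2$, so the values of $v$ at $u=0$ and $u=1$ agree within a factor $3$.
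\end{proof}

For $J\subset B^\circ$ we set
\[
v_J(\omega)=v(\omega,i\chi_J),\qquad A_J=\E\set{v_J},\qquad A_x=A_{\{x\}} .
\]
Thus $A_J$ is the average with absorbers on $J$, and $A_\emptyset$ is the physical average. If $b$ satisfies \eqref{bcond} and $Y$ is supported in $J$, then \eqref{ImZ} and Lemma~\ref{lemH} give, for $k\ge1$,
\begin{equation}\label{H1}
v(\omega,b)\le Cs^{-1}v_J(\omega),\qquad\abs{\partial_Y^kh(\omega,b)}\le C\norm Y^ks^{-k-1}v_J(\omega).
\end{equation}
Since $Z(\omega,b+\zeta\chi_J)=Z(\omega,b)+(\e^{\zeta/2}-1)\chi_JW\e^{b/2}$, we also have
\begin{equation}\label{H2}
\abs{\partial_\zeta^kh(\omega,b+\zeta\chi_J)\big|_{\zeta=0}}\le Cs^{-k-1}v_J(\omega).
\end{equation}
Splitting according to whether $\Theta_J\le\lambda^2$, and using \eqref{tail} and $v\le2$, we get for each fixed $q$
\begin{equation}\label{weight}
\E\set{(\abs J\Theta_J)^q\chi_{\mathcal A}\,v_J}\le\lambda^{C_q}\,\E\set{\chi_{\mathcal A}\,v_J}+O(\eta^\infty),
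\end{equation}
uniformly in $J\subset B^\circ$ and in the event $\mathcal A$.

\subsection{The cost of an absorber}

The first lemma bounds the effect of many absorbers by the effect of single ones.

\begin{lemma}\label{lemR}
For every nonempty $J\subset B^\circ$,
\[
A_J\le\lambda^C\Big(A_\emptyset+\max_{y\in J}A_y\Big)+O(\eta^\infty).
\]
\end{lemma}

\begin{proof}
Let $a(s)=\E\set{v(\omega,is\chi_J)}$ for $0\le s\le1$. Harnack's inequality for $\zeta\mapsto v(\omega,\zeta\chi_J)$ in the disc $\abs{\zeta-i}<1$ gives $a(s)\ge\frac s2A_J$.

By \eqref{covh}, the function $\partial_\zeta^2h(\omega,(is+\zeta)\chi_J)$ is $J$-covariant. So \eqref{H2}, Lemma~\ref{lemS} with $g=1$, and \eqref{weight} give
\[
\abs{a''(s)}\le\lambda^{C_0}A_J+O(\eta^\infty),\qquad0\le s\le1 .
\]
We apply the same argument to the $\{y\}$-covariant functions $\partial_\zeta h(\omega,\zeta\chi_y)$ and sum over $y\in J$. By the chain rule,
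\[
\abs{a'(0)}\le\lambda^{C}\max_{y\in J}A_y+O(\eta^\infty).
\]
Taylor's formula now yields
\[
\tfrac s2A_J\le A_\emptyset+s\lambda^C\max_{y\in J}A_y+s^2\lambda^{C_0}A_J+O(\eta^\infty).
\]
We take $s=\frac14\lambda^{-C_0}$.
\end{proof}

The second lemma bounds the effect of one absorber by the physical average plus a very small multiple of the effect of many.

\begin{lemma}\label{lemone}
Let $x\in\Lambda_{2L}(x_0)$, $J_0=\Lambda_\ell(x)$ and $J=\Lambda_{\ell+\varrho}(x)$. Then
\[
A_x\le\lambda\e^{\ell^d}A_\emptyset+O(\lambda^{-\infty})\,(A_{J_0}+A_J)+O(\eta^\infty).
\]
\end{lemma}

\begin{proof}
Fix a smooth $\varphi$ with $\chi_{[-1,1]}\le\varphi\le\chi_{[-2,2]}$, and set
\[
\cG=\set{\Theta_{J_0}\le3\tau},\qquad\cG'=\set{\Theta_{J_0}\le4\tau},\qquad g=1-\prod_{e\in\cB(J_0)}\varphi\pa{\tau^{-1}\log\rho_e(\omega_e)} .
\]
Then $g+\chi_{\cG}\ge1$ and $\supp g\subset\set{\Theta_{J_0}\ge\tau}$. By \eqref{tame}, the derivatives of $g$ of any fixed order are bounded by $C\tau^C$. We estimate $\E\set{g\,v(\omega,i\chi_x)}$ in Step~1, and $\E\set{\chi_{\cG}\,v(\omega,i\chi_x)}$ in Steps 2 and~3.

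\smallskip\noindent\emph{Step 1: atypical configurations.} The function
\[
F(\omega,\zeta)=h(\omega,i\chi_x+(\zeta+i)\chi_J)-h(\omega,i\chi_x+\zeta\chi_J)
\]
is $J$-covariant, and $\abs{F(\omega,is)}\le Cs^{-2}v_J(\omega)$ by \eqref{H2}. By \eqref{H1},
\[
v(\omega,i\chi_x)\le Cv_J(\omega)-\Rea F(\omega,0).
\]
So Lemma~\ref{lemS} and \eqref{weight} give
\[
\E\set{g\,v(\omega,i\chi_x)}\le\lambda^C\,\E\set{\chi_{\{\Theta_{J_0}\ge\tau\}}v_J}+O(\eta^\infty).
\]

All bonds in $\cB(J_0)$ lie in $J$. Suppose that $\omega'$ differs from $\omega$ only on these bonds and that $\Theta_{J_0}(\omega')\le\tau\le\Theta_{J_0}(\omega)$. Then Lemma~\ref{lemH}(ii) and \eqref{tame} give $v_J(\omega)\le C\Theta_{J_0}(\omega)^Cv_J(\omega')$. The condition on $\omega'$ has probability at least $\frac12$. Averaging over $\omega'$ we get $v_J\le C\Theta_{J_0}^C\bar v_J$ on $\set{\Theta_{J_0}\ge\tau}$, where $\bar v_J$ is the average of $v_J$ over the variables in $\cB(J_0)$. Since $\bar v_J$ is independent of $\Theta_{J_0}$, \eqref{tail} and $\tau=(\log\lambda)^2$ yield
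\begin{equation}\label{bad}
\E\set{g\,v(\omega,i\chi_x)}\le O(\lambda^{-\infty})A_J+O(\eta^\infty).
\end{equation}

\smallskip\noindent\emph{Step 2: shielding.} Let $\omega\in\cG'$. By \eqref{tame}, $\abs{\omega_e}\le\ell^{1/4}$ for $e\in\cB(J_0)$. Let $b$ satisfy \eqref{bcond} for the set $J_0$. We decompose $X=\chi_BZ(\omega,b)\chi_B$ according to $\Lambda_{\ell-\varrho}(x)$ and its complement in $B$:
\[
X=\begin{pmatrix}D&T^*\\T&X_0\end{pmatrix}.
\]
The matrix $\chi_{\partial B}X^{-1}\chi_{\partial B}$ depends only on the Schur complement $X_0-TD^{-1}T^*$. Since $h$ is exterior, for $Y$ supported in $\{x\}$ and small $u$ we have
\[
h(X+uY)=h\pa{X+T\pa{D^{-1}-(D+uY)^{-1}}T^*}.
\]
Hence $\partial_Yh(X)=\partial_{Y'}h(X)$, where $Y'=TD^{-1}YD^{-1}T^*$ is supported in $J_0$. The matrix $T$ annihilates vectors supported in $\Lambda_{\ell-2\varrho}(x)$, and $\Ima D\ge cs$. So Lemma~\ref{lemCT} gives
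\[
\norm{Y'}\le C\ell^{1/2}s^{-2}\e^{-cs\ell^{3/4}}\norm Y .
\]

Let $f(\zeta)=h(\omega,\zeta\chi_{J_0}+i\chi_x)-h(\omega,\zeta\chi_{J_0})$. We integrate the derivative of $h$ along $b=\zeta\chi_{J_0}+iu\chi_x$, $0\le u\le1$, and apply \eqref{H1} to $Y'$. For $\abs t\le1$, $0<s\le1$ and every $N$ this gives
\[
\abs{f(t+is)}\le C\ell^{1/2}s^{-4}\e^{-cs\ell^{3/4}}v_{J_0}(\omega)\le C_N\,\ell^{\frac12-\frac{3N}4}s^{-N-4}v_{J_0}(\omega).
\]
Let $\phi(t)=\varphi(2\ell^{1/2}t)$, so that $\supp\phi\subset[-\ell^{-1/2},\ell^{-1/2}]$ and $\norm{\phi^{(a)}}_1\le C_a\ell^{a/2}$. We apply Lemma~\ref{lemT} to $s\mapsto\int\phi(t)f(t+is)\,\di t$, moving up to $N+5$ derivatives onto $\phi$. (The same mechanism gives the kernel decay for smooth functions of Schr\"odinger operators in \cite{GK}.) The result is
\begin{equation}\label{shield}
\abs{\int\phi(t)f(t)\,\di t}\le C_N\,\ell^{3-\frac N4}v_{J_0}(\omega)\qquad\text{for every }N .
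\end{equation}

\smallskip\noindent\emph{Step 3: typical configurations.} Write $\Phi_t=\Phi_t^{J_0}$. While $\Theta_{J_0}\le5\tau$, each $\log\rho_e(\omega_e)$ changes along the flow at a rate of at most $C\tau^C$, by \eqref{tame}. So for $\abs t\le\ell^{-1/2}$ we have
\[
\cG\subset\Phi_t\cG'\subset\set{\Theta_{J_0}\le5\tau}.
\]
The image of the measure $\chi_{\cG'}\P$ under $\Phi_t$ has a density with respect to $\P$. This density vanishes off $\Phi_t\cG'$, and on $\Phi_t\cG'$ its logarithm is bounded in absolute value by $C\tau^C\ell^d\abs t$. It is therefore at most $\e^{\ell^d}$ when $\abs t\le\ell^{-1/2}$, and at least $\frac12$ on $\cG$ when $\abs t\le\lambda^{-1}$. Using \eqref{covh}, \eqref{shield} and $v\ge0$, we get
\begin{align*}
\E\set{\chi_{\cG}\,v(\omega,i\chi_x)}
&\le\lambda\,\E\set{\chi_{\cG'}\int\phi(t)\,v(\Phi_t\omega,i\chi_x)\,\di t}\\
&\le\lambda\,\E\set{\chi_{\cG'}\int\phi(t)\,v(\Phi_t\omega,0)\,\di t}+O(\lambda^{-\infty})A_{J_0}\\
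&\le\lambda\e^{\ell^d}A_\emptyset+O(\lambda^{-\infty})A_{J_0}.
\end{align*}
Adding \eqref{bad} proves the lemma.
\end{proof}

\begin{proposition}\label{propkey}
Let $k\ge1$ and $\kappa,p>0$. For sufficiently small $\eta$, and every diagonal $Y$ supported in $Q$ with $\norm Y\le1$,
\[
\abs{\E\set{\partial_Y^kh(\omega,0)}}\le\eta^{-\kappa}\,\E\set{\Rea h(\omega,0)}+\eta^p .
\]
\end{proposition}

\begin{proof}
We insert Lemma~\ref{lemR} into Lemma~\ref{lemone}. For small $\eta$ and $x\in\Lambda_{2L}(x_0)$ this gives
\[
A_x\le2\lambda\e^{\ell^d}A_\emptyset+\tfrac12\max_{\abs{y-x}\le\ell+\varrho}A_y+O(\eta^\infty).
\]
Starting from $x\in Q$, we can iterate this at least $\lambda^2$ times. Since $A_y\le2$ and $2^{-\lambda^2}=O(\eta^\infty)$, we get $A_x\le4\lambda\e^{\ell^d}A_\emptyset+O(\eta^\infty)$ on $Q$. By Lemma~\ref{lemR},
\[
A_Q\le\lambda^C\e^{\ell^d}A_\emptyset+O(\eta^\infty).
\]
By \eqref{cov}, the function $\e^{k\zeta/2}\partial_Y^kh(\omega,\zeta\chi_Q)$ is $Q$-covariant. So \eqref{H1}, Lemma~\ref{lemS} and \eqref{weight} give
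\[
\abs{\E\set{\partial_Y^kh(\omega,0)}}\le\lambda^CA_Q+O(\eta^\infty).
\]
Finally, $\ell^d\le\lambda^{d/(d+1)}$, so $\lambda^C\e^{\ell^d}\le\eta^{-\kappa}$ for small $\eta$.
\end{proof}

\subsection{An inequality of Bohr's type}

Fix $k\ge1$ and let $Y$ be as in Proposition~\ref{propkey}. For $u\in\C$ we define a linear functional on bounded exterior functions by
\[
\mathcal L_uh=\sum_{a=0}^k\frac{u^a}{a!}\,\E\set{\partial_Y^ah(\omega,0)} .
\]

\begin{lemma}\label{lemBohr}
For small $\eta$ and $\abs u\le\frac12\eta^{1/k}$ we have $\abs{\mathcal L_uh}\le(1+\eta^{4d})\sup_{\cT}\abs h$.
\end{lemma}

\begin{proof}
We may assume that $\abs h\le1$ and that $\mu:=\E\set{h(\omega,0)}$ is real and nonnegative. Proposition~\ref{propkey} applies to $1-h$ and gives
\[
\abs{\E\set{\partial_Y^ah(\omega,0)}}\le\eta^{-1/k}(1-\mu)+\eta^{4d},\qquad1\le a\le k .
\]
Since $\sum_{a\ge1}\abs u^a\le\eta^{1/k}$, we get $\abs{\mathcal L_uh}\le\mu+(1-\mu)+\eta^{4d}$.
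\end{proof}

\subsection{Proof of Theorem~\ref{thmmain}}

\begin{proof}
For an invertible operator $Z$ on $\ell^2(\Z^d)\otimes\C^2$ let
\[
\mathcal O(Z)=Z^{-1}\big((x_1,1),(y_1,1)\big)\;Z^{-1}\big((x_2,2),(y_2,2)\big).
\]
We have to estimate the derivatives of
\[
f(w)=\E\set{\fm\,\mathcal O(K_\omega+w_1\oplus w_2)},\qquad w=(w_1,w_2),
\]
at the points \eqref{wj}. Let $S$ consist of $x_1,y_1,x_2,y_2$ and the endpoints of the bonds that occur in $\fm$, so $\abs S\le8$.

The entries of $H_\omega$ in the rows indexed by $\Lambda_R(y)$ are bounded by $R^{1/2}$, except on an event of probability $O(R^{-\infty})$. So Lemma~\ref{lemCT} gives, for every bounded diagonal $W$,
\begin{equation}\label{CT}
\E\norm{(1-\chi_{\Lambda_R(y)})(K_\omega+W)^{-1}\chi_y}^2=O(R^{-\infty})\quad\text{if }\Ima W\ge\tfrac12R^{-1/4}.
\end{equation}

The main step is the following bound, in which the power of $\eta$ does not depend on the multi-index $\alpha$:
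\begin{equation}\label{claim}
\abs{\partial^\alpha f(w)}\le C_\alpha\eta^{-5}\quad\text{if }\Rea w_j\ge\delta/2,\quad\Ima w_j\ge\eta,\quad\abs{w_j}\le5/\delta .
\end{equation}
It suffices to prove this for small $\eta$.

The cubes $Q_n=\Lambda_L((2L+1)n)$, $n\in\Z^d$, tile $\Z^d$. Let $B_n=\Lambda_{3L}((2L+1)n)$. We sort the cubes into groups of three kinds.
\begin{enumerate}[(a)]
\item The cubes at distance greater than $\eta^{-4}$ from $S$ form one group.
\item Each cube $Q_n$ with $B_n\cap S\ne\emptyset$ is a group by itself.
\item The remaining cubes are grouped by the class of $n$ modulo $3\Z^d$.
\end{enumerate}
There are at most $1+9\cdot3^d$ groups. Let $Y_1,Y_2,\dots$ be the operators $\chi_\Omega\oplus0$ and $0\oplus\chi_\Omega$, where $\Omega$ runs over the unions of the groups. For real $t=(t_r)$ with $\abs{t_r}\le\delta/4$, the operator $W=w_1\oplus w_2+\sum_rt_rY_r$ is admissible. We set $\Psi(t)=\E\set{\fm\,\mathcal O(K_\omega+W)}$ and claim that
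\begin{equation}\label{pure}
\abs{\partial_{t_r}^k\Psi(t)}\le C_k\eta^{-5}\qquad\text{for all }r,\ k\text{ and }t .
\end{equation}
This is clear for $k=0$. Let $k\ge1$ and $Y=Y_r$.

\smallskip\noindent\emph{Kind} (a). Every term of $\partial_Y^k\mathcal O(K_\omega+W)$ contains a factor $Y(K_\omega+W)^{-1}\chi_{y_j}$. The other $k+1$ resolvents are bounded by $\eta^{-1}$. By \eqref{CT}, the left side of \eqref{pure} is $O(\eta^\infty)$.

\smallskip\noindent\emph{Kind} (b). Here $Y$ is supported in one cube $Q$. The flow $\Phi^Q$ multiplies $\fm$ by an exponential of the time. Together with \eqref{cov}, this shows that
\[
F(\omega,\zeta)=\e^{\beta\zeta}\,\fm(\omega)\,\partial_Y^k\mathcal O\pa{Z(\omega,\zeta\chi_Q)}
\]
is $Q$-covariant for a suitable real $\beta$ with $\abs\beta\le k+2$. By \eqref{ImZ}, the operator $Z=Z(\omega,is\chi_Q)$ satisfies $\norm{Z^{-1}}\le C\eta^{-1}$ and $\norm{\chi_QZ^{-1}\chi_Q}\le Cs^{-1}$. Hence $\abs{F(\omega,is)}\le C\abs{\fm}\eta^{-4}s^{-k}$. Lemma~\ref{lemS} bounds the left side of \eqref{pure} by $\lambda^C\eta^{-4}$.

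\smallskip\noindent\emph{Kind} (c). Number the cubes of the group $Q_1,\dots,Q_N$. Then $N\le C\eta^{-4d}$, and the boxes $B_1,\dots,B_N$ are disjoint from each other and from $S$. We freeze the variables of all bonds that do not lie in one of these boxes. This also freezes $\fm$.

Let $Z(X_1,\dots,X_N)$ be obtained from $K_\omega+W$ by replacing the diagonal block on each $B_i$ with a matrix $X_i$ such that $\Ima X_i>0$. Its imaginary part is at least $\eta\chi_S$. So the holomorphic function
\[
h(X_1,\dots,X_N)=\eta^2\,\mathcal O\pa{Z(X_1,\dots,X_N)}
\]
satisfies $\abs h\le1$. It is exterior in each variable. Indeed, $B_i^\circ$ is not coupled to the complement of $B_i$, and the Schur complement that eliminates $B_i^\circ$ involves $X_i$ only through $\chi_{\partial B_i}X_i^{-1}\chi_{\partial B_i}$.

Let $\mathcal L_u^{(i)}$ be the functional of Lemma~\ref{lemBohr} in the variable $X_i$, with direction $Y\chi_{Q_i}$. It acts by differentiating and averaging in $X_i$, so the result is again holomorphic and exterior in each remaining variable. Applying Lemma~\ref{lemBohr} $N$ times, we get
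\[
\abs{\mathcal L_u^{(1)}\cdots\mathcal L_u^{(N)}h}\le(1+\eta^{4d})^N\le C\qquad\text{for }\abs u\le\tfrac12\eta^{1/k}.
\]
The expression inside the absolute value is a polynomial in $u$. The variables in different boxes are independent, so its $k$-th derivative at $u=0$ is the conditional expectation of $\eta^2\partial_Y^k\mathcal O(K_\omega+W)$. By Cauchy's estimate this derivative is at most $C\eta^{-1}$ in absolute value. Multiplying by $\eta^{-2}\abs{\fm}$ and averaging over the frozen variables bounds the left side of \eqref{pure} by $C\eta^{-3}$.

\smallskip
This proves \eqref{pure}. Multiply $\Psi$ by a fixed smooth cutoff that equals $1$ near $t=0$ and is supported where all $\abs{t_r}<\delta/4$. By \eqref{pure}, the Fourier transform of the product is bounded by $C_k\eta^{-5}(1+\abs\xi)^{-k}$ for every $k$. So every mixed derivative of $\Psi$ at $t=0$ is $O(\eta^{-5})$. Each $\partial_{w_j}$ is a sum of derivatives $\partial_{t_r}$, and \eqref{claim} follows.

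Now let $w$ satisfy \eqref{wj}. By \eqref{claim}, Lemma~\ref{lemT} applies to $s\mapsto\partial^\alpha f(w_1+is,w_2+is)$ and gives $\abs{\partial^\alpha f(w)}\le C_\alpha$. The same argument gives this bound at $(w_1+is,w_2+is)$ for $0\le s\le1$.

It remains to prove the decay. Let $R=\max_j\abs{x_j-y_j}-1$ be large, and let $s_0=R^{-1/4}$. By \eqref{CT} and Cauchy's estimate, every derivative of $f$ at $(w_1+is_0,w_2+is_0)$ is $O(R^{-\infty})$. We compute $\partial^\alpha f(w)$ by Taylor's formula of order $4p$ at that point. The Taylor polynomial is $O(R^{-\infty})$, and the remainder is $O(s_0^{4p})=O(R^{-p})$. This is \eqref{main}.
\end{proof}

\section{Proof of the local Wegner estimate at two energies}

Now $H_\omega$ is the Anderson model \eqref{And}. Constants may depend on $d$, $M$, $\delta$ and the bound on the density.

As in \cite{AW,Kl2}, we use two eigenvalues as coordinates. The Jacobian is small only if the two eigenfunctions have nearly proportional moduli. Klopp \cite{Kl2} observed that they then nearly satisfy an equation that does not contain the potential. We use this equation to count the exceptional potentials in any dimension.

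\subsection{A counting lemma}

Write $\Lambda_r=\Lambda_r(0)$. Let $\mathcal N_\epsilon$ be the set of $\omega\in[-M,M]^{\Lambda_R}$ for which there exist $E,E'\in[-M-2d,M+2d]$, $\psi\in\R^{\Lambda_R}$ and $\sigma\in\{\pm1\}^{\Lambda_R}$ such that
\begin{gather*}
\abs{E-E'}\ge\delta,\qquad\psi(0)=1,\qquad\abs\psi\le2^R,\\
\abs{(H_\omega-E)\psi}\le\epsilon\quad\text{and}\quad\abs{(H_\omega-E')(\sigma\psi)}\le\epsilon\quad\text{on }\Lambda_{R-1}.
\end{gather*}

\begin{lemma}\label{lemcount}
There is $R=R(d)$ such that the Lebesgue measure of $\mathcal N_\epsilon$ is at most $C\epsilon^5$.
\end{lemma}

\begin{proof}
Choose $R>201$ with $50\,(5/4)^{R-200}>2(2R+1)^d$. We may assume that $\epsilon$ is small. Let $\omega\in\mathcal N_\epsilon$. Round $E$ and $E'$ to multiples of $\epsilon$, and round $\psi(j)$ to $\epsilon m_j$ with $m_j\in\Z$. For $j\in\Lambda_{R-1}$ we get
\begin{align}
\Big|(\omega_j-E)m_j-\sum_{j'\sim j}m_{j'}\Big|&\le C,\label{eqa}\\
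\Big|(E'-E)m_j-\sum_{j'\sim j}(1-\sigma_j\sigma_{j'})m_{j'}\Big|&\le C.\label{eqb}
\end{align}
The second inequality comes from eliminating $\omega_j$ between the two equations.

Set $n_j=\lfloor\log_2(1+\abs{m_j})\rfloor$, $S_r=\sum_{j\in\Lambda_r}n_j$ and $q=\log_2(1/\epsilon)$. Then $S_R\le2(2R+1)^dq$. Let $\mathbf e$ be the first unit vector. The equation for $\psi$ at $j+\mathbf e$ gives $\abs{\psi(j)}\le\epsilon+C\abs{\psi(j')}$ for some $j'$ with $\abs{j'-j}\le2$ whose first coordinate is larger than that of $j$. Starting from $j=0$, we find $100$ distinct sites in $\Lambda_{200}$ at which $\abs\psi\ge c$. Hence $S_{200}\ge50q$. By the choice of $R$, there is $r\in[200,R-1]$ with
\[
S_{r+1}\le\tfrac54S_r .
\]
Let $P$ be the set of even sites or the set of odd sites of $\Lambda_r$, chosen so that $\sum_{j\in P}n_j\ge\frac12S_r$.

There are at most $C\epsilon^{-2}q^C$ choices for $E$, $E'$, $\sigma$, $(n_j)$, $r$ and $P$. Fix one. The neighbors of the sites of $P$ lie in $\Lambda_{r+1}\setminus P$. By \eqref{eqb}, the values of $m$ on $\Lambda_{r+1}\setminus P$ leave boundedly many possibilities on $P$. So there are at most $C2^{S_{r+1}-S_r/2}\le C2^{3S_r/4}$ possibilities for $m$ on $\Lambda_{r+1}$. For each of them, \eqref{eqa} confines every $\omega_j$ with $j\in\Lambda_r$ to an interval of length $C2^{-n_j}$. The fixed choice therefore accounts for a measure of at most $C2^{-S_r/4}\le C\epsilon^{12}$. Summing over the choices proves the lemma.
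\end{proof}

\subsection{Proof of Theorem~\ref{thmW2}}

\begin{proof}
We first work on a torus $\Lambda$ of side larger than $2R+2$. Off the zero set of the discriminant, which is a null set, the eigenvalues $E_k$ of $H^{(\Lambda)}_\omega$ are simple. With real normalized eigenfunctions $\psi_k$ we have $\partial_{\omega_j}E_k=\psi_k(j)^2$.

We say that $\psi$ is peaked at $x$ if $\abs{\psi(j)}\le2^{\abs{j-x}}\abs{\psi(x)}$ for all $j$; compare the dominating sites of \cite{RV}. Given $x_0$, let $x$ maximize $2^{-\abs{j-x_0}}\abs{\psi(j)}$ over $j$. Then $\psi$ is peaked at $x$, and $\psi(x_0)^2\le4^{-\abs{x-x_0}}\psi(x)^2$. These weights are summable in $x$, so it suffices to show that
\begin{equation}\label{peaked}
\E\Big\{{\sum_{k,l}}'\psi_k(x)^2\psi_l(y)^2\Big\}\le C\abs{I_1}\abs{I_2}\qquad\text{for all }x,y .
\end{equation}
Here the sum runs over the pairs with $E_k\in I_1$, $E_l\in I_2$, $\psi_k$ peaked at $x$, and $\psi_l(y)\ne0$.

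For such a pair let $\psi=\psi_k/\psi_k(x)$ and $\phi=\psi(y)\psi_l/\psi_l(y)$. Then
\begin{equation}\label{Jac}
\mathcal J_j^{kl}:=\det\frac{\partial(E_k,E_l)}{\partial(\omega_j,\omega_y)}=\psi_k(x)^2\psi_l(y)^2\pa{\psi(j)^2-\phi(j)^2}.
\end{equation}
For $j\ne y$, with all other variables fixed, we have
\begin{equation}\label{Bez}
\int{\sum_{k,l}}'\abs{\mathcal J_j^{kl}}\,\di\omega_j\,\di\omega_y\le4\abs{I_1}\abs{I_2}.
\end{equation}
Indeed, a point $(\omega_j,\omega_y)$ with $(E_k,E_l)=(E,E')$ and $\mathcal J_j^{kl}\ne0$ is a nondegenerate common zero of $\det(H_\omega^{(\Lambda)}-E)$ and $\det(H_\omega^{(\Lambda)}-E')$. These polynomials have degree at most two, so by B\'ezout's theorem there are at most four such points. Each point determines $k$ and $l$, and \eqref{Bez} follows from the area formula.

We split the sum in \eqref{peaked} according to the size of
\[
\Delta=\max_{j\in\Lambda_R(x)}\abs{\psi(j)^2-\phi(j)^2}.
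\]
By \eqref{Jac} and \eqref{Bez}, the pairs with $\Delta>1$ contribute at most $C\abs{I_1}\abs{I_2}$. If $\Delta\le\epsilon^2$, then $\abs{\sigma\psi-\phi}\le\epsilon$ on $\Lambda_R(x)$ for suitable signs $\sigma$. In that case the potential on $\Lambda_R(x)$, translated to the origin, lies in $\mathcal N_{C\epsilon}$. In particular, $\Delta=0$ occurs only on a null set.

Let $\epsilon=2^{-a}$ with $a=0,1,2,\dots$, and consider the pairs with $\epsilon^2/4<\Delta\le\epsilon^2$. Let $n$ be the number of sites in $\Lambda_R(x)\cup\{y\}$, and divide the range $[-M,M]^n$ of their variables into cubes of side $2M\epsilon$. A cube that meets the condition defining $\mathcal N_{C\epsilon}$ satisfies the condition defining $\mathcal N_{C'\epsilon}$ throughout. By Lemma~\ref{lemcount}, there are at most $C\epsilon^{5-n}$ such cubes. On each of them we use
\[
\psi_k(x)^2\psi_l(y)^2\le4\epsilon^{-2}\sum_{j\in\Lambda_R(x)\setminus\{y\}}\abs{\mathcal J_j^{kl}},
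\]
apply \eqref{Bez}, and integrate the other $n-2$ variables over the cube. These pairs contribute at most
\[
C\epsilon^{5-n}\,\epsilon^{-2}\,\epsilon^{n-2}\abs{I_1}\abs{I_2}=C\epsilon\abs{I_1}\abs{I_2}.
\]
Summing over $a$ gives \eqref{peaked}, and so proves the theorem in finite volume.

As $\Lambda\uparrow\Z^d$, the spectral measures at $x$ and $y$ converge weakly. Fatou's lemma gives \eqref{W2} for open intervals. The general case follows by enlarging the intervals slightly and using $\delta/2$ in place of $\delta$.
\end{proof}

\end{document}
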